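\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\R}{\mathbf{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\renewcommand{\sl}{\mathfrak{sl}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Ein}{\widetilde{\mathbf{Ein}}{}^{1,n-1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{Span}
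\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\id}{id}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}

\title[Essential actions of the affine and Heisenberg groups]{Essential conformal actions of the affine and Heisenberg groups on compact Lorentz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth compact Lorentz manifold of dimension at least $3$ is conformally flat if it carries an essential conformal action of a connected Lie group which has exponential growth or a non-abelian nilradical. This extends Pecastaing's theorems on $\PSL(2,\R)$ to a large class of solvable groups, beginning with the affine group of the line. For essential actions of non-abelian nilpotent groups, we show that the manifold is a quotient of the universal cover of the Einstein universe. One step of the proof concerns an arbitrary conformal flow: its conformal distortion is subexponential on the support of the Weyl-Cotton tensor. These results settle new cases of the Lorentzian Lichnerowicz conjecture.
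\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Ferrand and Obata (\cite{Fer71}, \cite{Oba71}), the round sphere is the only compact Riemannian manifold whose conformal group preserves no metric in the conformal class. In Lorentzian signature, Frances constructed infinitely many topological types of compact manifolds with this property (\cite{Fra05}). All of them are \textit{conformally flat}, that is, locally conformal to Minkowski space. This article is about the question of whether that is forced.

\begin{dfn}
A group of conformal transformations of $(M,g)$ is \textit{inessential} if it preserves a metric conformal to $g$, and \textit{essential} otherwise.
\end{dfn}

The \textit{Lorentzian Lichnerowicz conjecture}, which originates in \cite{DG91}, is the following statement.

\medskip
\noindent\textit{A compact Lorentz manifold of dimension at least $3$ whose conformal group is essential is conformally flat.}
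\medskip

It fails without compactness (\cite{Ale85}) and in higher signature (\cite{Fra15}). For real-analytic metrics, it holds in dimension $3$ (\cite{FM23}) and when the fundamental group is finite (\cite{MP22}). See \cite{Meh25} for a locally homogeneous setting. Again in the analytic case, Dumitrescu, Frances, Melnick, Pecastaing and Zeghib obtained conformal flatness when some conformal vector field is essential on every neighbourhood of one of its singularities (\cite{DFMPZ}).

\medskip

Another approach is to make an algebraic assumption on the group. Pecastaing proved that an essential action of a Lie group locally isomorphic to $\PSL(2,\R)$ implies conformal flatness, first for analytic metrics (\cite{Pec17}), and then for smooth ones (\cite{Pec18}). Less is known for solvable groups. Frances and Melnick treated nilpotent groups of the maximal possible nilpotence degree, which is $3$ (\cite{FM10}). For the other non-abelian nilpotent groups, and for certain solvable ones, Pecastaing showed that \textit{some open subset} is conformally flat (\cite{Pec23}). For a smooth metric, this does not determine the geometry of the rest of the manifold. The affine group $\Aff(\R)$ belongs to the list of groups for which no flat open subset is obtained there (\cite{Pec23}, Proposition 1.9).

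\medskip

We say that a connected Lie group $H$ has \textit{exponential growth} if $\ad(X)$ has an eigenvalue outside $i\R$ for some $X \in \h$, and \textit{polynomial growth} otherwise. Our main result is the following.

\begin{thm}
\label{thm:main}
Let $(M^n,g)$, $n \geq 3$, be a smooth compact connected Lorentz manifold, and let $H$ be a connected Lie group acting faithfully and conformally on $M$. Assume that $H$ has exponential growth, or that its nilradical is not abelian. If the action is essential, then $(M,g)$ is conformally flat.
\end{thm}

The first assumption holds for $\PSL(2,\R)$, but also for its subgroup $\Aff^+(\R)$, for $\mathrm{SOL}$, and for every $\R \ltimes_{\e^{tA}} \R^k$ such that $A$ has an eigenvalue outside $i\R$. The second holds for the Heisenberg and oscillator groups. For the affine group, the result appears to be new even for analytic metrics. Applied to the identity component of the conformal group, it gives:

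\begin{cor}
\label{cor:identity}
Let $(M^n,g)$, $n\geq 3$, be a smooth compact connected Lorentz manifold which is not conformally flat. If $\Conf(M,g)_0$ is essential, then it has polynomial growth and its nilradical is abelian.
\end{cor}

We do not prove the conjecture for the groups left over by this corollary, which include abelian groups and groups of Euclidean motions. For nilpotent groups, we obtain a global conclusion, which was known in nilpotence degree $3$ (\cite{FM10}). Let $\Ein = (\mathbf{S}^{n-1} \times \R, \ g_{\mathbf{S}^{n-1}} - \d t^2)$ be the universal cover of the Einstein universe.

\begin{thm}
\label{thm:nilpotent}
Let $(M^n,g)$, $n\geq 3$, be a smooth compact connected Lorentz manifold on which a connected, non-abelian, nilpotent Lie group acts faithfully, conformally and essentially. Then the universal cover of $M$ is conformally diffeomorphic to $\Ein$.
\end{thm}

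The case of exponential growth rests on a result about a single vector field.

\begin{thm}
\label{thm:flow}
Let $\phi^t$ be a conformal flow on a smooth compact connected Lorentz manifold $(M^n,g)$, $n \geq 3$, and write $(\phi^t)^*g = \lambda_t g$. Let $K$ be the complement of the largest conformally flat open subset of $M$. Then $\frac{1}{t}\log \lambda_t \to 0$ uniformly on $K$ as $t \to \pm\infty$.
\end{thm}

In particular, an analytic metric is conformally flat as soon as the distortion of a conformal flow grows or decays exponentially along one orbit. When this orbit is a fixed point, that is the central case of \cite{DFMPZ}. Theorem \ref{thm:flow} requires neither analyticity nor a singularity.

\subsection*{Organization of the proof}

In Section \ref{s:inessential}, we give criteria for inessentiality and reduce Theorems \ref{thm:main} and \ref{thm:nilpotent} to two statements, one about affine relations and one about Heisenberg relations between conformal vector fields.

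Theorem \ref{thm:flow} is proved in Section \ref{s:flow}. The delicate case is that of an attracting closed light-like geodesic. Non-flat plane waves have such dynamics, so the compactness of $M$ has to be used. We postpone this case to Section \ref{s:basin}, where we study the boundary of the basin of attraction.

Section \ref{s:main} passes from flat open subsets to the whole manifold. In the affine case, we show that if the Weyl-Cotton tensor is non-zero somewhere, then the region where the dynamics is isometric is open and closed. In the Heisenberg case, we show that the light cones of the points of one closed geodesic refocus and sweep out all of $M$.

\subsection*{Conventions and notations}

Throughout, $(M^n,g)$ is a smooth compact connected Lorentz manifold without boundary, and $n \geq 3$. Norms and distances refer to an auxiliary Riemannian metric. We denote by $U$ the open set where the Weyl tensor $W$ (the Cotton tensor if $n=3$) is non-zero, so that $K = \bar{U}$. Both sets are conformally invariant.

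For a conformal map $f$, we write $f^*g = \lambda_f g$. For a conformal vector field $X$, we write $L_X g = 2\psi_X g$, and $\phi_X^t$ is its flow. The distortion of this flow is $\lambda_t = \exp (2\int_0^t \psi_X \circ \phi_X^s \, \d s)$. A \textit{Heisenberg triple} is a triple $(A,B,Z)$ of conformal vector fields with $[A,B] = Z \neq 0$ and $[A,Z]=[B,Z]=0$.

\section{Inessential actions}
\label{s:inessential}

\subsection{Criteria for inessentiality}

The invariant metrics below come from a classical normalization, used in the same way in \cite{Pec17}.

\begin{lem}
\label{lem:normalization}
Let $B$ and $C$ be conformal vector fields. On an open set where $g(B,B)>0$ and $g([C,B],B)=0$, the field $C$ is Killing for $g_0 = g/g(B,B)$.
\end{lem}

\begin{proof}
We have $0 = C \cdot g_0(B,B) = (L_Cg_0)(B,B)$, and $L_Cg_0$ is proportional to $g_0$.
\end{proof}

The next two statements are essentially contained in \cite{Pec23}, Section 3. We include short proofs.

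\begin{lem}
\label{lem:heis_free}
Let $(A,B,Z)$ be a Heisenberg triple. If $Z$ vanishes nowhere, then $g(B,Z)=0$ and $g(B,B)>0$ on $M$.
\end{lem}

\begin{proof}
If $C \in \Span(A,B,Z) \setminus \R Z$, choose $C'$ in this span with $[C',C]=Z$. Then $(\phi_{C'}^t)^*C = C+tZ$. If $C$ vanished at $x$, we would have $C = tZ$ at $\phi_{C'}^t(x)$, and $C$ would be unbounded. So $A,B,Z$ are everywhere linearly independent.

Let $\lambda_t$ be the distortion of $\phi_A^t$. We have
\[
g_{\phi_A^t(x)}(B,B) = \lambda_t(x)\, g_x(B+tZ,B+tZ).
\]
If $g_x(Z,Z)$ or $g_x(B,Z)$ were non-zero, then $\lambda_t(x)$ would tend to $0$. As $\phi_A^t$ preserves $A$ and $Z$, these fields would span a totally isotropic plane at any limit point of the orbit of $x$, which is impossible in Lorentzian signature. Thus $Z$ is light-like, and $B$ is orthogonal to $Z$ and independent of it. Hence $B$ is space-like.
\end{proof}

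\begin{cor}
\label{cor:nilpotent}
Let $N$ be a connected, non-abelian, nilpotent Lie group acting faithfully and conformally on $M$. If $N$ is essential, then $\n$ contains a Heisenberg triple $(A,B,Z)$ such that $Z$ has a zero.
\end{cor}

\begin{proof}
Suppose there is no such triple. Choose a non-central $B \in \n$ such that $[\n,B]$ is central. For $C \in \n$, either $[C,B]=0$ or $(C,B,[C,B])$ is a Heisenberg triple, and the second case does occur. By Lemmas \ref{lem:heis_free} and \ref{lem:normalization}, $g/g(B,B)$ is an $N$-invariant metric on $M$.
\end{proof}

\subsection{General essential actions of connected Lie groups}

The following two propositions are proved in Section \ref{s:main}.

\begin{prop}
\label{prop:affine}
Assume that $(M,g)$ is not conformally flat. Let $X,Y_1,Y_2$ be conformal vector fields such that $Y=Y_1+iY_2 \neq 0$ and $[X,Y]=(1+ib)Y$, with $b \in \R$. Then $b=0$, and on all of $M$ we have $g(X,X)>0$ and $g(X,Y_1)=g(X,Y_2)=0$.
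\end{prop}

\begin{prop}
\label{prop:heisenberg}
If there is a Heisenberg triple $(A,B,Z)$ such that $Z$ has a zero, then the universal cover of $M$ is conformally diffeomorphic to $\Ein$.
\end{prop}

Theorem \ref{thm:nilpotent} follows from Corollary \ref{cor:nilpotent} and Proposition \ref{prop:heisenberg}. To reach an arbitrary group $H$, we use three known results on compact Lorentz manifolds.
\begin{enumerate}
\item[(a)] The Lie algebra of the isometry group is the direct sum of a compact semi-simple algebra, an abelian algebra, and an algebra which is trivial, Heisenberg, oscillator, or $\sl(2,\R)$ (\cite{AS97}, \cite{Zeg98}). In particular, if some $\ad(X)$ has a non-zero real eigenvalue, then it contains $\sl(2,\R)$.
\item[(b)] If $\Conf(M,g)_0$ is essential and its Lie algebra contains $\sl(2,\R)$, then $(M,g)$ is conformally flat (\cite{Pec18}, Corollary 1.2).
\item[(c)] A connected solvable Lie subgroup of $\Conf(M,g)$ whose nilradical is inessential is itself inessential (\cite{Pec23}, Theorem 2).
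\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Propositions \ref{prop:affine} and \ref{prop:heisenberg}]
We suppose that $(M,g)$ is not conformally flat and show that $H$ is inessential.

If $H$ has exponential growth, then Proposition \ref{prop:affine} and Lemma \ref{lem:normalization} give $X,Y \in \h$, with $[X,Y]=Y \neq 0$, which are Killing fields of $g/g(X,X)$. By (a) and (b), $\Conf(M,g)_0$ is inessential, and so is $H$.

If $H$ has polynomial growth, then a Levi subgroup $S$ of $H$ is compact, and the nilradical is non-abelian by assumption. The nilradical is inessential by Theorem \ref{thm:nilpotent}. By (c), the radical $R$ preserves a metric conformal to $g$. Since $R$ is normal, the average of this metric over $S$ is invariant under $H=SR$.
\end{proof}

\section{Orbits with exponential distortion}
\label{s:flow}

\subsection{The tractor bundle and light-like geodesics}
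\label{ss:tractor}

We use the normal Cartan connection in its linear form. See \cite{BEG94} and \cite{Cap08} for the following facts. The conformal class determines a vector bundle $\T \to M$ with a metric $\langle\,,\rangle$ of signature $(2,n)$, a metric connection $\nabla$, and an isotropic line subbundle $\LL$. Conformal maps lift to $\T$ and preserve these data. Let $\mathsf{P}$ be the Schouten tensor of $g$.

\begin{enumerate}
\item[(T1)] Differentiating sections of $\LL$ identifies $TM$ with $\Hom(\LL,\LL^\perp/\LL)$. The metric $g$ gives a section $\xi$ of $\LL$ with $g(v,w) = \langle \nabla_v\xi,\nabla_w\xi\rangle$. The curvature $\Omega(v,w)$ of $\nabla$ kills $\LL$, induces $W(v,w)$ on $TM$, and vanishes outside $K$.

\item[(T2)] A conformal vector field $X$ acts on sections of $\T$ by $\nabla_X - s_X$, where $s_X$ is a section of $\so(\T)$ which vanishes nowhere if $X \neq 0$. We have
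\[
s_X\xi \equiv \nabla_X\xi \ \text{ mod } \LL, \qquad \nabla_v s_X = \Omega(v,X), \qquad s_{[X,Y]} = \Omega(X,Y) - [s_X,s_Y].
\]
Thus $X(p)=0$ if and only if $s_X$ preserves $\LL_p$. In that case $s_X$ induces $D_pX$ on $T_pM$.

\item[(T3)] Along an affinely parametrized light-like geodesic $c$, we have $\xi'' = -\mathsf{P}(c',c')\xi$. So $\Pi_c = \Span(\xi,\xi')$ is a parallel, totally isotropic plane, in which $\LL$ turns with non-zero speed. Light-like lines in $T_pM$ correspond in this way to totally isotropic planes containing $\LL_p$.

\item[(T4)] The map $I \mapsto \sigma = \langle I,\xi\rangle$ is a bijection from local parallel sections of $\T$ to local solutions of
\begin{equation}
\label{eq:einstein}
\nabla \d\sigma + \sigma \mathsf{P} \in \R g \quad \text{at every point.}
\end{equation}
The value of $I$ at a point is determined by the $2$-jet of $\sigma$ there. If $\sigma$ is a solution for $g$, then $h\sigma$ is a solution for $h^2g$.
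\end{enumerate}

We also need the classical form of a non-zero conformal vector field whose $1$-jet vanishes at $p$. In normal coordinates,
\begin{equation}
\label{eq:order2}
X(v) = \beta(v)v - \tfrac12 g_p(v,v)\beta^\sharp + O(\|v\|^3), \qquad \beta = \d_p\psi_X \neq 0.
\end{equation}

Let $\mathcal{P} \to M$ be the compact bundle of light-like lines. Light-like geodesics define a conformally invariant one-dimensional foliation of $\mathcal{P}$. The lift of a conformal vector field $X$ to $\mathcal{P}$ therefore projects to a vector field on each local leaf space. The zeros of these projections form a closed union of leaves $\mathcal{P}_X \subset \mathcal{P}$, namely the geodesics to which $X$ is tangent. If $X(p)=0$, every light-like eigenline of $D_pX$ belongs to $\mathcal{P}_X$. From (T2) and (T3) we get:

\begin{enumerate}
\item[(T5)] If $X$ is tangent to a light-like geodesic $c$, then $s_X$ is parallel along $c$ and preserves $\Pi_c$. In a parallel trivialization along $c$, the flow acts on $\T$ by $\exp(ts_X)$. The zeros of $X$ on $c$ are the points where $\LL$ is an eigenline of $s_X|_{\Pi_c}$. They are isolated in $c$, unless $X$ vanishes on all of $c$.
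\end{enumerate}

\subsection{Degenerating sequences of conformal maps}

For $v \in TM$, let $J_v$ be the endomorphism $w \mapsto W(w,v)v$. Then $\Theta(v) = \tr(J_v^2)$ is a smooth, conformally invariant quartic form on $M$, a version of the Bel-Robinson tensor. The following lemma is a variant of an argument of Frances (\cite{Fra07}).

\begin{lem}
\label{lem:degeneration}
Let $x \in U$, and let $f_k$ be conformal diffeomorphisms such that $f_k(x) \to y$, $\lambda_{f_k}(x) \to 0$ and $D_xf_k \to L$. Then $n \geq 4$, the image of $L$ is a light-like line $\R e$, and $\Theta_y(e)>0$.
\end{lem}

\begin{proof}
Put $\lambda_k = \lambda_{f_k}(x)$. By the Cartan decomposition of $O(1,n-1)$, after extraction there are convergent frames at $x$ and at $f_k(x)$ in which $g$ reads $2u_1u_n+u_2^2+\cdots+u_{n-1}^2$ and
\begin{equation}
\label{eq:cartan}
D_xf_k = \mathrm{diag}\big(\mu_k,\sqrt{\lambda_k},\ldots,\sqrt{\lambda_k},\lambda_k/\mu_k\big), \qquad \mu_k \geq \sqrt{\lambda_k}.
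\end{equation}
Here $\mu_k$ converges, so $\Lambda^2D_xf_k \to 0$. In dimension $3$, the Cotton tensor is an invariant section of $\Lambda^2T^*M \otimes T^*M$, and it would vanish at $x$. So $n \geq 4$.

Let $(e_1,\ldots,e_n)$ be the limit frame at $y$, and $E = \Span(e_2,\ldots,e_{n-1})$. View $W$ as a bilinear form on $\Lambda^2TM$. Then $W_x$ is the pull-back of $W_{f_k(x)}$ by $\lambda_k^{-1/2}\Lambda^2D_xf_k$. These maps converge to a map with image in $e_1 \wedge E$, which is zero if $\mu_k \to 0$. Since $W_x \neq 0$, we get $\Ima L = \R e_1$, and $W_y$ is non-zero on $e_1 \wedge E$. Now $J_{e_1}$ kills $e_1$ and takes values in $e_1^\perp$, and it induces a non-zero symmetric endomorphism of the Euclidean space $e_1^\perp/\R e_1$. Hence $\Theta_y(e_1)>0$.
\end{proof}

When $L \neq 0$, local arguments cannot give flatness. The next proposition uses the compactness of $M$, and is proved in Section \ref{s:basin}.

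\begin{prop}
\label{prop:basin}
Let $f$ be a conformal diffeomorphism of $M$ which fixes pointwise an embedded circle $\gamma$. Assume that $\lambda_f$ is a constant $\rho^2$ on $\gamma$, with $0<\rho<1$. Then $\B = \{x \ | \ d(f^k(x),\gamma) \to 0\}$ is a conformally flat open neighbourhood of $\gamma$, on which $\lambda_{f^k} \to 0$.
\end{prop}

\subsection{Singularities with non-trivial distortion}

In the rest of this section, $X$ is a conformal vector field, with flow $\phi^t$ and distortion $\lambda_t$, and $\psi=\psi_X$.

\begin{prop}
\label{prop:singularity}
If $X(p)=0$ and $\psi(p)<0$, then $p$ has a conformally flat neighbourhood in which the points $x$ with $\lim_{t \to +\infty}\lambda_t(x) = 0$ are dense.
\end{prop}

For analytic metrics, it is shown in \cite{DFMPZ} that a saddle of this kind forces a contracting singularity elsewhere. We recover this phenomenon in the smooth case by looking at the space of light-like geodesics.

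\begin{proof}
Call $x$ \textit{contracted} if $\|D_x\phi^t\| \to 0$ as $t \to +\infty$. Such a point satisfies $\lambda_t(x) \to 0$, and it is not in $U$ by Lemma \ref{lem:degeneration}. So the conclusion holds whenever contracted points are dense near $p$. This is the case if $p$ is a sink, meaning that all eigenvalues of $D_pX$ have negative real part.

Suppose $p$ is not a sink. Since $D_pX - \psi(p)\id \in \so(1,n-1)$, the map $D_pX$ has a real eigenvalue $\kappa(p) \geq 0$ with a light-like eigenline. Let $\gamma \subset \mathcal{P}_X$ be the corresponding leaf, which we also view as an immersed curve in $M$.

\textit{The leaf $\gamma$ is a circle.} At a point of $\mathcal{P}_X$, linearize the vector field induced on the local leaf space. The characteristic polynomial of this linearization is continuous on $\mathcal{P}_X$ and constant along leaves. Let $q$ be a zero of $X$ on $\gamma$, let $\ell$ be the tangent line of $\gamma$ there, and let $\kappa(q)$ be the eigenvalue of $D_qX$ on $\ell$. The roots of the polynomial are the eigenvalues of $D_qX$ on $T_qM/\ell$ and on $\Hom(\ell,\ell^\perp/\ell)$. Their real parts are
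\begin{equation}
\label{eq:spectrum}
\psi(q) \ \ (n-2 \text{ times}), \qquad 2\psi(q)-\kappa(q), \qquad \psi(q)-\kappa(q) \ \ (n-2 \text{ times}).
\end{equation}
For $q=p$ they are all negative. So every point of $\bar{\gamma}$ gives a non-degenerate, hence isolated, zero in the local leaf space. It follows that $\bar\gamma$ is a compact $1$-manifold, and $\gamma$ is a circle. Moreover, at every zero $q \in \gamma$, the eigenvalues of $D_qX$ on $T_qM/\ell$ have negative real part.

\textit{First case: $X$ vanishes on $\gamma$.} The tangent line of $\gamma$ at $q$ is then $\ker D_qX$, so $\gamma$ is embedded in $M$. The sum of the numbers (\ref{eq:spectrum}) is $(2n-2)\psi(q)$, so $\psi$ is constant on $\gamma$. We conclude by applying Proposition \ref{prop:basin} to $\phi^1$.

\textit{Second case: the zeros of $X$ on $\gamma$ are isolated.} By (T5), there is no other case. Consider a zero $q\in\gamma$ with $\kappa(q)=0$. Then $\gamma$ is a center manifold at $q$. The strong stable foliation (\cite{HPS77}) gives $C^2$ coordinates $(u,w) \in \R \times \R^{n-1}$ centered at $q$, with $\gamma = \{w=0\}$, in which $X$ reads
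\[
\dot u = a(u), \qquad \dot w = b(u,w), \qquad b(u,0)=0,
\]
and the eigenvalues of $\partial_wb(0,0)$ have negative real part. So $w_t$ decays exponentially as long as the orbit stays near $q$. If $u_0 \neq 0$ and $u_t \to 0$, then $(u_0,w_0)$ is contracted. Indeed, $\partial u_t/\partial u_0 = a(u_t)/a(u_0) \to 0$, and the variation of $w_t$ solves a linear equation whose matrix tends to $\partial_wb(0,0)$ and whose forcing term tends to $0$.

Now let $z \in \gamma$ with $X(z) \neq 0$. Its forward orbit converges to a zero $q\in\gamma$ with $\kappa(q) \leq 0$. Either $q$ is a sink, or the preceding paragraph applies. In both cases, $z$ has a neighbourhood in $M$ consisting of contracted points.

Near $p$, we also have coordinates $(u,w)$ with $\gamma=\{w=0\}$, in which $u$ evolves autonomously and $w$ decays exponentially. If $\kappa(p)=0$ they are the ones above, and if $\kappa(p)>0$ they are topological coordinates given by the Hartman-Grobman theorem. Fix a small $\delta>0$. If $(u_0,w_0)$ is close enough to $p$ and $u_0 \neq 0$, there are two possibilities. Either $\kappa(p)=0$ and $u_t \to 0$, or the orbit enters the neighbourhood just found for one of the points $z=(\pm\delta,0)$. In both cases $(u_0,w_0)$ is contracted.
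\end{proof}

\subsection{Invariant measures: Proof of Theorem \ref{thm:flow}}

Suppose that the convergence fails. A limit of averages over orbit segments is then an invariant probability measure on $K$ for which $\psi$ has non-zero integral. Passing to an ergodic component, and changing $X$ to $-X$ if necessary, we get an ergodic probability measure $\mu$ on $K$ with $\chi := \int \psi \, \d\mu<0$. By Proposition \ref{prop:singularity}, $\mu$ is not a Dirac mass, so $X \neq 0$ almost everywhere.

We use Pesin theory to find a closed orbit, as is done in \cite{Pec18}. By the form (\ref{eq:cartan}) of a conformal linear map, the Lyapunov exponents of $\mu$ are $\chi+r,\chi,\ldots,\chi,\chi-r$ for some $r \geq 0$. By recurrence, the exponent of the vector $X$ is $0$. Hence $\chi+r=0$, and the other $n-1$ exponents are negative.

By the stable manifold theorem (\cite{Rue79}), there are a recurrent point $x \in K$ and a closed $(n-1)$-disc $D$ centered at $x$, transverse to $X$, such that the diameter of $\phi^t(D)$ tends to $0$. For a large $t$ such that $\phi^t(x)$ is close to $x$, the map $\phi^t$ followed by the local projection along the flow sends $D$ into itself. A fixed point of this map lies on a closed orbit $\gamma$. The point $x$ is asymptotic to $\gamma$ and recurrent, so $x \in \gamma$.

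We may take $x$ generic for Birkhoff's theorem. If $T$ is the period of $\gamma$, then $\phi^T$ fixes $\gamma$ pointwise, with distortion $\e^{2\chi T}<1$ along $\gamma$. By Proposition \ref{prop:basin}, $\gamma$ has a conformally flat neighbourhood. This contradicts $x \in K$. \qed

\section{Proof of the main theorem}
\label{s:main}

\subsection{Affine relations: Proof of Proposition \ref{prop:affine}}

Here $U \neq \emptyset$, and $\phi^t$ and $\lambda_t$ are the flow and the distortion of $X$. We have $D\phi^t(Y_x) = \e^{-(1+ib)t}Y_{\phi^t(x)}$. If one of the functions $g(Y_j,Y_k)$ or $g(X,Y_j)$ is non-zero at $x$, this gives $\lambda_t(x) = O(\e^{-t})$ as $t \to +\infty$. By Theorem \ref{thm:flow}, all these functions vanish on $K$.

In particular, $Y_1$ and $Y_2$ are pointwise collinear on $U$. Up to exchanging their names, we have $Y_1 \neq 0$ and $Y_2 = hY_1$ on some non-empty connected open set. As both fields are conformal, the symmetric product of $\d h$ and $g(Y_1,\cdot)$ is proportional to $g$. Its rank is at most $2$, so $\d h = 0$. Thus $Y_1$ and $Y_2$ are linearly dependent over $\R$, and $b=0$.

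From now on $Y$ is a real vector field, $[X,Y]=Y\neq 0$, and $g(Y,Y)=g(X,Y)=0$ on $K$.

\subsubsection{Extending the orthogonality relations}

\begin{lem}
\label{lem:continuation}
Assume $U \neq \emptyset$, and let $X_1,X_2$ be conformal vector fields. If $h = g(X_1,X_2)$ vanishes on $U$, then it vanishes on $M$.
\end{lem}

\begin{proof}
Let $c$ be an affinely parametrized light-like geodesic, and $m = \mathsf{P}(c',c')$. We claim that, along $c$,
\begin{equation}
\label{eq:third_order}
h''' + 4mh' + 2m'h = 0.
\end{equation}
At points of $K$ this is clear, because $h$ vanishes there to infinite order. Outside $K$, the sections $s_{X_1}$ and $s_{X_2}$ are parallel by (T1) and (T2). Then $h = \langle s_{X_1}\xi,s_{X_2}\xi\rangle$ is a parallel quadratic form evaluated on $\xi$, and (\ref{eq:third_order}) follows from $\xi''=-m\xi$.

Let $V \supset U$ be the interior of $\{h=0\}$. By (\ref{eq:third_order}), $h$ vanishes on every light-like geodesic which meets $V$. The union of these geodesics is open, so it is contained in $V$. Any two points of $M$ are joined by a broken light-like geodesic, hence $V=M$.
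\end{proof}

So $g(Y,Y)=g(X,Y)=0$ on $M$. It remains to prove that the $\phi^t$-invariant open set $\OO = \{g(X,X)>0\}$ is all of $M$.

\begin{lem}
\label{lem:zero_Y}
Every zero $p$ of $Y$ has a conformally flat neighbourhood in which the points $x$ with $\lim_{t \to -\infty}\lambda_t(x)=0$ are dense. Moreover, $X(p)=0$.
\end{lem}

\begin{proof}
Since $g(Y,Y)=0$, the image of $D_pY$ is totally isotropic, so $D_pY$ has rank at most $1$. An element of $\R\id \oplus \so(1,n-1)$ of rank at most $1$ is zero. Thus $Y$ has the form (\ref{eq:order2}), with $\beta = \d_p\psi_Y \neq 0$.

The terms of order $2$ in $g(X,Y)=0$ give $\beta(v)g_p(X_p,v) = \frac12 g_p(v,v)\beta(X_p)$. Comparing ranks, we get $X_p=0$. The terms of order $3$ then give $\beta \circ D_pX = 2\psi_X(p)\beta$. On the other hand, differentiating $\psi_Y = \psi_{[X,Y]} = X\cdot\psi_Y - Y\cdot\psi_X$ at $p$ gives $\beta = \beta \circ D_pX$. Hence $\psi_X(p)=\frac12$, and Proposition \ref{prop:singularity} applies to $-X$.
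\end{proof}

\begin{lem}
\label{lem:spacelike}
A compact $\phi_Y^s$-invariant set $F$ containing no zero of $Y$ is contained in $\OO$.
\end{lem}

\begin{proof}
At $x \in F$, the vector $X_x$ is orthogonal to the light-like vector $Y_x$. If it is not space-like, then $X_x = cY_x$ for some $c\in\R$. Since $(\phi_Y^s)^*X = X-sY$, we get $X = (c-s)Y$ at $\phi_Y^s(x)$ for all $s$. This is impossible, because $\|Y\|$ is bounded below on $F$.
\end{proof}

\subsubsection{Stability of the isometric region}

On $\OO$, the flow $\phi^t$ is isometric for $g_0 = g/g(X,X)$. Call an open set $V$ \textit{confined} if it is $\phi^t$-invariant and $\bar{V} \subset \OO$. By Lemmas \ref{lem:zero_Y} and \ref{lem:spacelike}, $U$ is confined.

\begin{lem}
\label{lem:confined}
If $V$ is confined, then $\bar{V}$ is $\phi_Y^s$-invariant and is contained in a confined set.
\end{lem}

\begin{proof}
The $g_0$-volume of $V$ is finite and invariant. By Poincaré's theorem, the points which are recurrent in both time directions are dense in $V$. Let $x\in V$ be such a point, with $\phi^{t_k}(x) \to x$ and $t_k \to +\infty$. Then
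\[
\phi^{t_k}(\phi_Y^s(x)) = \phi_Y^{s\e^{-t_k}}(\phi^{t_k}(x)) \to x.
\]
As $V$ is open and invariant, $\phi_Y^s(x) \in V$. So $\bar{V}$ is $\phi_Y^s$-invariant.

We now construct an unstable direction. By Lemma \ref{lem:zero_Y}, $Y$ does not vanish on $\OO$. For $x \in \bar{V}$, the light-like vectors $N \in T_xM$ with $g_0(N,Y)=1$ form an affine space over the Euclidean space $Y_x^\perp/\R Y_x$. The maps $\e^{-t}D\phi^t$ permute these spaces and multiply distances by $\e^{-t}$. By the contraction principle, there is a unique continuous section $N$ over $\bar{V}$ such that $D\phi^t(N_x) = \e^tN_{\phi^t(x)}$ for all $t$.

Let $\exp$ be the exponential map of $g_0$. Choose $\varepsilon>0$ such that $c_x(s) = \exp_x(sN_x)$ is defined for $x \in \bar{V}$ and $|s| \leq \varepsilon$. For $t\geq 0$, we have $\phi^{-t}(c_x(s)) = c_{\phi^{-t}(x)}(\e^{-t}s)$. The recurrence argument, applied in negative time, shows that $c_x(s) \in \bar{V}$ for a dense set of $x\in\bar V$. By continuity, this holds for all $x \in \bar{V}$.

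For small $\delta>0$, the set
\[
\mathcal{N} = \{\exp_x(aY_x+w) \ | \ x \in \bar{V}, \ |a|<\delta, \ w \perp Y_x, \ w \perp N_x, \ g_0(w,w)<\delta^2\}
\]
is relatively compact in $\OO$, and $\phi^t(\mathcal{N}) \subset \mathcal{N}$ for $t \geq 0$. It is a neighbourhood of every $x \in \bar{V}$. Indeed, the curve $c_x$ lies in $\bar{V}$ and is transverse to $Y^\perp$ at $x$, so the restriction of $\exp$ to the bundle $Y^\perp$ along $c_x$ is a local diffeomorphism at $0_x$.

Let $V'$ be the interior of $\mathcal{N}$. For $t \geq 0$, the open set $\phi^t(V') \subset V'$ has the same finite volume as $V'$, so it is dense in $V'$. Thus $\bar{V'}$ is invariant under the whole flow, and its interior is a confined set containing $\bar{V}$.
\end{proof}

Let $\mathcal{V} \supset U$ be the union of all confined sets. Its closure is $\phi_Y^s$-invariant by Lemma \ref{lem:confined}. For each $x \in \mathcal{V}$, the function $t \mapsto \lambda_t(x) = g_{\phi^t(x)}(X,X)/g_x(X,X)$ is bounded away from $0$. By Lemma \ref{lem:zero_Y}, $\bar{\mathcal{V}}$ contains no zero of $Y$. By Lemma \ref{lem:spacelike}, $\mathcal{V}$ is itself confined, and Lemma \ref{lem:confined} gives $\bar{\mathcal{V}} \subset \mathcal{V}$. Since $M$ is connected, $\mathcal{V} = \OO = M$. \qed

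\subsection{Heisenberg relations: Proof of Proposition \ref{prop:heisenberg}}

Let $(A,B,Z)$ be a Heisenberg triple such that $Z$ has a zero. We identify $\so(2,n)$ with $\Lambda^2\R^{2,n}$.

\subsubsection{A closed geodesic of singularities}

It is proved in \cite{Pec23} that $Z$ has a zero with trivial $1$-jet. We give a direct proof of the precise form that we need.

\begin{lem}
The compact set $\Sigma = \{p \ | \ Z(p)=0, \ s_Z(p)^2=0\}$ is non-empty.
\end{lem}

\begin{proof}
The lift of $\phi_A^t$ conjugates the pair $(s_B+ts_Z,s_Z)$ at $x$ to the pair $(s_B,s_Z)$ at $\phi_A^t(x)$. So the spectral radius of $s_B(x)+ts_Z(x)$ is bounded in $t$, and $s_Z(x)$ is nilpotent.

Among the $O(2,n)$-conjugacy classes taken by $s_Z$ at zeros of $Z$, choose one, $\mathcal{C}$, of minimal dimension. The boundary of $\mathcal{C}$ consists of classes of smaller dimension. Hence $F = \{x \ | \ Z(x)=0, \ s_Z(x) \in \mathcal{C}\}$ is compact. It is $\phi_A^t$-invariant, and $[s_B,s_Z]=0$ on $F$ by (T2).

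Let $z \in \mathcal{C}$ and suppose that $z^2 \neq 0$. Jordan blocks of $z$ of even size $2k$ come in pairs, each spanning a subspace of signature $(2k,2k)$ (\cite{CM93}, Ch.~9). Such a pair would have $k=1$ and a definite orthogonal complement, which forces $z^2=0$. So all blocks have odd size. Complete $z$ to a standard triple $(z,h,z^-)$ spanning a copy of $\sl(2,\R)$. The eigenvalues of $\ad(h)$ are then even, and the centralizer of $z$ splits into eigenspaces $\cc = \cc_0 \oplus \cc_2 \oplus \cc_4 \oplus \cdots$.

Put $\nu_z(c) = \tr(cz^-)$ for $c \in \cc$. This form vanishes on $\cc_j$ for $j \neq 2$. It also vanishes on $[\cc_0,\cc_2]$, because $\cc_0$ commutes with $z^-$. So it vanishes on $[\cc,\cc]$. By Kostant's theorem (\cite{CM93}, Ch.~3 and 9), two choices of the triple are conjugate under $\exp(\cc_2 \oplus \cc_4\oplus\cdots)$. Therefore $\nu_z$ depends only on $z$. Thus $(z,c) \mapsto \nu_z(c)$ is a conjugation-invariant function of commuting pairs with $z \in \mathcal{C}$. It is continuous since $\mathcal{C}$ is homogeneous, and $\nu_z(z)$ is a non-zero constant $\nu$.

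The continuous function $\Phi = \nu_{s_Z}(s_B)$ on $F$ then satisfies $\Phi \circ \phi_A^t = \Phi + t\nu$. This contradicts the compactness of $F$.
\end{proof}

Let $p \in \Sigma$ and $z = s_Z(p)$. The image $\Pi$ of $z$ is a totally isotropic plane, and $\ker z = \Pi^\perp$. Being nilpotent, $z$ kills the invariant line $\LL_p$. Every isotropic vector of $\Pi^\perp$ lies in $\Pi$, so $\LL_p \subset \Pi$. It follows that $z(\LL_p^\perp) \subset \LL_p$, that is, $D_pZ=0$. Hence $Z$ is tangent to every light-like geodesic $c$ through $p$, and (T5) gives the following alternative.
\begin{itemize}
\item If $\Pi_c = \Pi$, then $c$ is contained in $\Sigma$.
\item Otherwise, $z|_{\Pi_c}$ is nilpotent with kernel $\LL_p$. The zeros of $Z$ on $c$ are the points where $\LL$ coincides with the parallel transport of $\LL_p$, and they belong to $\Sigma$.
\end{itemize}

By (\ref{eq:order2}), the derivative at $p$ of the map $v \mapsto D_vZ$ has its kernel in $\R\beta^\sharp$. So near $p$, the set $\Sigma$ is contained in a smooth curve. Consequently $\Sigma$ is a finite disjoint union of embedded closed light-like geodesics.

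Fix one of them, $\Delta$. The flows of $A$ and $B$ preserve $\Sigma$, so $A$ and $B$ are tangent to $\Delta$. By (T2) and (T5), the sections $a = s_A$, $b = s_B$ and $z=s_Z$ are parallel along $\Delta$, they preserve $\Pi = \Pi_\Delta$, and
\[
[a,b]=-z, \qquad [a,z]=[b,z]=0.
\]
Let $a_{\mathrm n}$ and $b_{\mathrm n}$ be the nilpotent Jordan components of $a$ and $b$. Since $\ad(a)^2b=\ad(b)^2a=0$, the semi-simple component of each of $a,b$ commutes with the other element. Therefore
\begin{equation}
\label{eq:nilpotent_parts}
[a_{\mathrm n},b_{\mathrm n}] = [a,b_{\mathrm n}] = -z.
\end{equation}

\subsubsection{Refocusing of the light cones}

We say that a light-like geodesic ray issued from $p$ \textit{returns} if $\LL$ comes back along it to the parallel transport of $\LL_p$. Its \textit{first segment} runs from $p$ to the first point where this happens. These notions are conformally invariant. By (T3), returning is an open condition, and the first segment depends continuously on the ray.

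\begin{lem}
\label{lem:elliptic}
Along $\Delta$, followed indefinitely in either direction, $\LL$ makes infinitely many turns in $\Pi$.
\end{lem}

\begin{proof}
The holonomy $m \in O(\T_p)$ of $\nabla$ around $\Delta$ commutes with $a$, $b$ and $z$. It suffices to prove that $m|_\Pi$ lies in a compact subgroup of $\GL(\Pi)$. Indeed, $\Pi$ then has a parallel Euclidean structure along $\Delta$, for which the angular speed of $\LL$ is bounded below.

If this fails, the hyperbolic or the unipotent Jordan component of $m$ acts non-trivially on $\Pi$. Its logarithm $c \in \so(2,n)$ has real spectrum, commutes with $a_{\mathrm n}$, $b_{\mathrm n}$ and $z$, and satisfies $c|_\Pi \neq 0$.

Let $E$ be the Euclidean space $\Pi^\perp/\Pi$. The centralizer of $z$ is $(\sl(\Pi) \oplus \so(E)) \ltimes \uu$, where $\uu = \Pi \wedge \Pi^\perp$. We have $\uu/\R z = \Pi \otimes E$, and the bracket of $v \otimes f$ and $v' \otimes f'$ is $\pm\langle f,f'\rangle \, v \wedge v'$. The elements $a_{\mathrm n}$, $b_{\mathrm n}$ and $c$ have real spectrum, hence no $\so(E)$-component. The restrictions of $a_{\mathrm n}$ and $b_{\mathrm n}$ to $\Pi$ commute with $c|_\Pi$ in $\sl(\Pi)$, so they are multiples of it. Subtracting multiples of $c$, we obtain $a',b' \in \uu$ which commute with $c$ and satisfy $[a',b']=-z$. Their classes in $\Pi \otimes E$ lie in $\ker(c|_\Pi) \otimes E$. Since $\dim\ker(c|_\Pi) \leq 1$, we get $[a',b']=0$, a contradiction.
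\end{proof}

\begin{lem}
\label{lem:return}
Every light-like ray issued from a point $p \in \Delta$ returns.
\end{lem}

\begin{proof}
We first find $C \in \Span(A,B)$ vanishing at $p$ such that $D_pC$ has a non-zero nilpotent component. The restrictions $a|_\Pi$ and $b|_\Pi$ commute in $\sl(\Pi)$, so they are linearly dependent. After a unimodular change of $(A,B)$, we may assume that $b|_\Pi=0$. Then $B(p)=0$.

Suppose that $C=B$ is not suitable. Then $b_{\mathrm n}$ acts trivially on $\LL_p$ and on $\LL_p^\perp/\LL_p$, so it belongs to the abelian algebra $\LL_p \wedge \LL_p^\perp$. Write $b_{\mathrm n} = \xi \wedge f$. We have $f \in \Pi^\perp$ because $b_{\mathrm n}$ kills $\Pi$, and $f \notin \Pi$ by (\ref{eq:nilpotent_parts}). So $\langle f,f\rangle>0$, and $b_{\mathrm n}^2$ has image $\LL_p$. Now $[a,b_{\mathrm n}^2] = -zb_{\mathrm n}-b_{\mathrm n}z = 0$. Hence $a$ preserves $\LL_p$, and $A(p)=0$. By (\ref{eq:nilpotent_parts}), $a_{\mathrm n} \notin \LL_p \wedge \LL_p^\perp$. So $C=A$ is suitable.

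The group $D_p\phi_C^t$ acts on the sphere of light-like lines of $T_pM$ as a parabolic Möbius flow. Such a flow has a unique fixed point, to which all orbits converge. Here the fixed point is $T_p\Delta$. The two rays tangent to $\Delta$ return by Lemma \ref{lem:elliptic}, and so do all nearby rays. By conformal invariance, all rays issued from $p$ return.
\end{proof}

Let $O$ be the union of the interiors of the first segments issued from points of $\Delta$ and not tangent to $\Delta$. Each of these open segments is an orbit of $Z$, and its two ends are in $\Sigma$.

\begin{lem}
We have $O = M \setminus \Sigma$.
\end{lem}

\begin{proof}
The union of all the closed first segments issued from $\Delta$ is compact, and $O$ is its intersection with $M \setminus \Sigma$. So $O$ is closed in $M \setminus \Sigma$, which is connected since $n \geq 3$. It remains to see that $O$ is open.

As $O$ is $\phi_Z^t$-invariant, it suffices to consider a point $\exp_p(v)$, where $p \in \Delta$ and $v$ is a small light-like vector not tangent to $\Delta$. Put $c(t) = \exp_p(tv)$. Consider the map $(q,w) \mapsto \exp_q(w)$ on the $n$-dimensional manifold of non-zero light-like vectors based on $\Delta$. It sends a neighbourhood of $(p,v)$ into $O$. The variations with $q=p$ give the hyperplane $c'(1)^\perp$. A variation moving $q$ along $\Delta$ gives a Jacobi field $J$ for which $g(J,c')$ is constant. This constant is non-zero, since $J(0)$ and $v$ are independent light-like vectors. So the map is a local diffeomorphism at $(p,v)$.
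\end{proof}

\subsubsection{Conformal flatness and completeness}

We now use the dynamics of $Z$ on light cones, in the spirit of \cite{FM10}. Let $x \in O$ lie on a first segment issued from $p \in \Delta$. Then $\phi_Z^t(x) \to p$ as $t$ tends to one of $\pm\infty$. In a parallel trivialization along the segment, $\phi_Z^t$ acts on $\T$ by $1+tz$, and $z\xi_x$ spans $\LL_p$. A tangent vector at $x$ is a map $\xi_x \mapsto \eta$ mod $\LL_x$, with $\eta \in \LL_x^\perp$. Its image by $D\phi_Z^t$ is
\[
(t^{-1}+z)\xi_x \longmapsto (t^{-1}+z)\eta \ \text{ mod } \LL.
\]
This converges to $z\xi_x \mapsto z\eta$, and $z\eta \in \Pi$. So $D_x\phi_Z^t$ converges to a linear map with image in $T_p\Delta$. In particular, the distortion at $x$ tends to $0$.

The flow of $Z$ acts trivially on $T_pM$. Therefore each $\Omega_p(v,w)$ commutes with $z$ and preserves $\Pi$, so each $W_p(v,w)$ preserves the line $T_p\Delta = \R e$. Thus $J_e^2=0$ and $\Theta_p(e)=0$. By Lemma \ref{lem:degeneration}, $x \notin U$. Since $O$ is dense, $(M,g)$ is conformally flat.

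\medskip

Let $\mathrm{dev} : \tilde{M} \to \Ein$ be a developing map, and use it to time-orient $\tilde{M}$. It sends first segments onto first segments. In $\Ein$, the future first segments issued from $(x,t)$ follow half great circles and end at $(-x,t+\pi)$. Let $\tilde{\Delta}$ be a component of the preimage of $\Delta$. By Lemma \ref{lem:elliptic}, $\mathrm{dev}$ maps it diffeomorphically onto a whole light-like line $\Lambda = \{(\delta(t),t)\}$, where $\delta$ is a great circle with unit speed.

Let $\mathcal{E}$ be the space of pairs made of a future first segment issued from $\tilde{\Delta}$ and a point on it. Let $\Psi : \mathcal{E} \to \tilde{M}$ be the map giving this point. If $(x,t) \notin \Lambda$, the equation $t_0 + d_{\mathbf{S}^{n-1}}(\delta(t_0),x) = t$ has exactly one solution $t_0$. Existence follows from the intermediate value theorem, and uniqueness from the equality case of the triangle inequality. So the proper map $\mathrm{dev} \circ \Psi$ is onto, and it is injective over the complement of $\Lambda$.

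The elements of $\mathcal{E}$ lying over $\Lambda$ are the points of the segments along $\tilde{\Delta}$ and the ends of the other segments. The final ends form a connected subset of the preimage of $\Sigma$ which meets $\tilde{\Delta}$, so they lie in $\tilde{\Delta}$. Hence $\Psi$ is constant on the fibers of $\mathrm{dev} \circ \Psi$, and it descends to a continuous section $\Ein \to \tilde{M}$ of $\mathrm{dev}$. The image of a section of a local diffeomorphism is open and closed. Therefore $\mathrm{dev}$ is a diffeomorphism. \qed

\section{The basin of an attracting circle: Proof of Proposition \ref{prop:basin}}
\label{s:basin}

In the analytic case, a pp-wave metric is found in \cite{DFMPZ}, following \cite{MP22}, near a singularity with the same linear dynamics as $f$. We begin by constructing a smooth analogue of this metric on the whole basin. We then show that a non-flat basin would contain a compact stable manifold.

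\subsection{A homothetic metric on the basin}

For $q \in \gamma$, the Lorentz isometry $\rho^{-1}D_qf$ has the eigenvalue $\rho^{-1}>1$. So $T_qM$ is the sum of the light-like line $T_q\gamma$, a light-like line on which $D_qf = \rho^2$, and a space-like subspace on which $D_qf$ is a similarity of ratio $\rho$. Choose the auxiliary metric so that this splitting is orthogonal, and so that it agrees with $g$ on the last factor. On a small closed tubular neighbourhood of $\gamma$, there are constants $\rho'<1$ and $C$ such that
\[
d(f(x),\gamma) \leq \rho' d(x,\gamma), \qquad d(f(x),x) \leq C\, d(x,\gamma), \qquad \|D_xf\| \leq 1+C\,d(x,\gamma).
\]
So $\B$ is open. On this neighbourhood, $f^k$ converges uniformly and exponentially fast, and $Df^k$ is bounded. By the chain rule and induction on $r$, the derivatives of order $r$ of $f^k$ grow at most polynomially in $k$. The interpolation inequality $\|\cdot\|_{C^r}^2 \leq C_r \|\cdot\|_{C^0}\|\cdot\|_{C^{2r}}$ then shows that the convergence is exponential in every $C^r$ norm.

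Thus $f^k$ converges in $C^\infty_{\mathrm{loc}}(\B)$ to a smooth retraction $\varpi : \B \to \gamma$ with $\varpi \circ f = \varpi$. The function $\log(\lambda_f/\rho^2)$ vanishes on $\gamma$, so the series $\sum_j \log(\lambda_f/\rho^2) \circ f^j$ converges in the same sense. Hence
\[
g_0 = \lim_{k\to\infty} \rho^{-2k}(f^k)^*g
\]
is a smooth metric on $\B$, conformal to $g$, with $f^*g_0 = \rho^2g_0$. In particular $\lambda_{f^k} \to 0$.

For an arc $J \subset \gamma$, put $\B_J = \varpi^{-1}(J)$. Passing to the limit in $S=(f^k)^*S$, we see that
\begin{equation}
\label{eq:pullback}
\text{every continuous $f$-invariant covariant tensor $S$ on $\B_J$ satisfies } S = \varpi^*(S|_J).
\end{equation}
The map $f$ preserves the Levi-Civita connection $\nabla^0$ of $g_0$. So the acceleration of $\gamma$ is fixed by $Df$, hence tangent to $\gamma$. Thus $\gamma$ is a light-like geodesic, up to parametrization.

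\subsection{Two Einstein scales}

Assume from now on that $\B$ meets $U$. By Lemma \ref{lem:degeneration}, $n \geq 4$ and there is $q \in \gamma$ such that $\Theta$ is positive on $T_q\gamma \setminus \{0\}$. Let $J$ be a small open arc around $q$, and let $s$ be a $g_0$-affine parameter on $J$. We regard functions on $J$ as functions on $\B_J$ through $\varpi$.

The tensor $\nabla^0\d s$ and the Schouten tensor $\mathsf{P}^0$ of $g_0$ are $f$-invariant. By (\ref{eq:pullback}),
\[
\nabla^0\d s = 0, \qquad \mathsf{P}^0 = m(s)\,\d s^2
\]
for some smooth function $m$. So every solution $a(s)$ of $a''+ma=0$ solves (\ref{eq:einstein}) for $g_0$. Shrinking $J$, choose two independent solutions $a_1,a_2$ with $a_1>0$ on $\bar{J}$. Then $u = a_2/a_1$ is a coordinate on $\bar{J}$. Write $g = h^2g_0$ with $h>0$, and put $\sigma = ha_1$. By (T4), the functions $\sigma$ and $u\sigma$ solve (\ref{eq:einstein}) for $g$ on $\B_J$, and
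\begin{equation}
\label{eq:g0}
g_0 = (a_1/\sigma)^2 g.
\end{equation}

Again by (\ref{eq:pullback}), we have $\Theta = \tau(u)\,\d u^4$ on $\B_J$. For $J$ small, $\tau$ is bounded below by a positive constant. Since $\Theta$ is bounded on the compact manifold $M$, it follows that
\begin{equation}
\label{eq:bounded}
\|\d u\| \text{ is bounded on } \B_J.
\end{equation}

\subsection{The boundary of the basin}

\begin{lem}
\label{lem:closed}
The fiber $\varpi^{-1}(q)$ is closed in $M$.
\end{lem}

\begin{proof}
Otherwise, a sequence $x_k \in \varpi^{-1}(q)$ converges to a point outside $\B$. The largest open Riemannian ball centered at $x_k$ and contained in $\B_J$ has radius tending to $0$. Fix $k$ large and call this ball $D$. It is convex, and by (\ref{eq:bounded}), $\varpi(D)$ lies in a compact sub-arc of $J$. There is a point $y \in \partial D \setminus \B_J$, and by continuity of $\varpi$ we have $y \notin \B$. The function $u$ extends to a Lipschitz function on $\bar{D}$. Put $u_0=u(y)$ and $\hat\sigma = (u-u_0)\sigma$.

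A parallel section of $\T$ over $D$ extends smoothly to $\bar{D}$ by parallel transport along the radii. By (T4), $\sigma$ and $\hat\sigma$ are therefore smooth on $\bar{D}$, they solve (\ref{eq:einstein}) there, and their $2$-jets at $y$ are non-zero.

\medskip

\textit{Step 1: $\sigma(y) \neq 0$.} Suppose that $\sigma(y)=0$. Then $\hat\sigma = O(d(\cdot,y)^2)$, so the $1$-jet of $\hat\sigma$ vanishes at $y$. By (\ref{eq:einstein}), its Hessian at $y$ is $\kappa g_y$, with $\kappa \neq 0$. The form $\alpha = \d_y\sigma$ is non-zero, since otherwise we would have $\hat\sigma = O(d(\cdot,y)^3)$.

Let $v \in T_yM$ point strictly into $D$, with $\alpha(v) \neq 0$. Along a curve leaving $y$ with velocity $v$, we have
\[
\sigma = t\alpha(v)+O(t^2), \qquad \hat\sigma = \tfrac12 \kappa t^2g_y(v,v)+O(t^3), \qquad \d\hat\sigma = \kappa t\,g_y(v,\cdot)+O(t^2).
\]
So, as $t \to 0$, the form $\d u = \d(\hat\sigma/\sigma)$ converges to
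\[
\theta_v = \frac{\kappa}{\alpha(v)}\left(g_y(v,\cdot) - \frac{g_y(v,v)}{2\alpha(v)}\,\alpha\right).
\]
By continuity of $\Theta$ on $M$, we have $\Theta_y = \tau(u_0)\theta_v^4$. Hence $\theta_v = \pm\theta$, for a form $\theta$ independent of $v$. Then $g_y(v,\cdot) \in \Span(\theta,\alpha)$ for all $v$ in a non-empty open subset of $T_yM$. This is impossible, since $n>2$.

\medskip

\textit{Step 2: $y \in \B$.} By Step 1, the function $u = u_0+\hat\sigma/\sigma$ is smooth up to $y$. So are $s$ and, by (\ref{eq:g0}), the metric $g_0$. Let $c : [0,1] \to \bar{D}$ be the radius ending at $y$. Let $v(t) \in T_{c(0)}M$ be the $\nabla^0$-parallel transport of $c'(t)$ back to $c(0)$. We call $v$ the developed velocity of $c$. It is smooth on $[0,1]$.

A curve is recovered from its origin and its developed velocity by solving an ordinary differential equation in the frame bundle of $(\B,g_0)$. Since $f$ preserves $\nabla^0$, the curve $f^j \circ c|_{[0,1)}$ has origin $f^j(c(0))$ and developed velocity $Df^j(v(t))$. As $j \to \infty$, these data converge, uniformly on $[0,1]$, to $q$ and
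\[
D\varpi(v(t)) = \d s(v(t))\,\partial_s = (s \circ c)'(t)\,\partial_s,
\]
where we used that $\d s$ is parallel. For the limit data, the solution exists on all of $[0,1]$: it is the curve in $J$ with parameter $s(c(t))$. By continuous dependence, for large $j$ the solution with data $(f^j(c(0)),Df^j(v))$ also exists on $[0,1]$ inside $\B$. It agrees with $f^j \circ c$ on $[0,1)$. Therefore $f^j(y) \in \B$, and $y \in \B$. This contradicts the choice of $y$.
\end{proof}

By Lemma \ref{lem:closed}, $\varpi^{-1}(q)$ is a compact subset of $\B$. The diffeomorphism $f$ maps it onto itself, and $f^k \to q$ uniformly on it. So it is reduced to the point $q$. But $\varpi$ is a submersion at $q$, so this fiber contains a hypersurface. This contradiction shows that $\B \cap U = \emptyset$, and Proposition \ref{prop:basin} is proved. \qed

\begin{thebibliography}{DFMPZ25}

\bibitem[AS97]{AS97} S. Adams and G. Stuck, \textit{The isometry group of a compact Lorentz manifold I, II}, Invent. Math. \textbf{129} (1997).

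\bibitem[Ale85]{Ale85} D. Alekseevsky, \textit{Self-similar Lorentzian manifolds}, Ann. Global Anal. Geom. \textbf{3} (1985).

\bibitem[BEG94]{BEG94} T. N. Bailey, M. G. Eastwood and A. R. Gover, \textit{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. \textbf{24} (1994).

\bibitem[Cap08]{Cap08} A. \v{C}ap, \textit{Infinitesimal automorphisms and deformations of parabolic geometries}, J. Eur. Math. Soc. \textbf{10} (2008).

\bibitem[CM93]{CM93} D. Collingwood and W. McGovern, \textit{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DG91]{DG91} G. D'Ambra and M. Gromov, \textit{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry \textbf{1} (1991).

\bibitem[DFMPZ25]{DFMPZ} S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing and A. Zeghib, \textit{A local Lorentzian Ferrand-Obata theorem for conformal vector fields}, arXiv:2511.03713.

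\bibitem[Fer71]{Fer71} J. Lelong-Ferrand, \textit{Transformations conformes et quasi-conformes des variétés riemanniennes compactes}, Acad. Roy. Belg. Cl. Sci. Mém. \textbf{39} (1971).

\bibitem[Fra05]{Fra05} C. Frances, \textit{Sur les variétés lorentziennes dont le groupe conforme est essentiel}, Math. Ann. \textbf{332} (2005).

\bibitem[Fra07]{Fra07} C. Frances, \textit{Causal conformal vector fields, and singularities of twistor spinors}, Ann. Global Anal. Geom. \textbf{32} (2007).

\bibitem[Fra15]{Fra15} C. Frances, \textit{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups \textbf{20} (2015).

\bibitem[FM10]{FM10} C. Frances and K. Melnick, \textit{Conformal actions of nilpotent groups on pseudo-Riemannian manifolds}, Duke Math. J. \textbf{153} (2010).

\bibitem[FM23]{FM23} C. Frances and K. Melnick, \textit{The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds}, J. Reine Angew. Math. \textbf{803} (2023).

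\bibitem[HPS77]{HPS77} M. Hirsch, C. Pugh and M. Shub, \textit{Invariant manifolds}, Lecture Notes in Math. \textbf{583}, Springer, 1977.

\bibitem[Meh25]{Meh25} L. Mehidi, \textit{Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting}, preprint, 2025.

\bibitem[MP22]{MP22} K. Melnick and V. Pecastaing, \textit{The conformal group of a compact simply connected Lorentzian manifold}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Oba71]{Oba71} M. Obata, \textit{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971).

\bibitem[Pec17]{Pec17} V. Pecastaing, \textit{Essential conformal actions of $\PSL(2,\R)$ on real-analytic compact Lorentz manifolds}, Geom. Dedicata \textbf{188} (2017), arXiv:1510.08812.

\bibitem[Pec18]{Pec18} V. Pecastaing, \textit{Lorentzian manifolds with a conformal action of $\mathrm{SL}(2,\R)$}, Comment. Math. Helv. \textbf{93} (2018), arXiv:1609.00358.

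\bibitem[Pec23]{Pec23} V. Pecastaing, \textit{Conformal actions of solvable Lie groups on closed Lorentzian manifolds}, arXiv:2307.05436.

\bibitem[Rue79]{Rue79} D. Ruelle, \textit{Ergodic theory of differentiable dynamical systems}, Publ. Math. IHÉS \textbf{50} (1979).

\bibitem[Zeg98]{Zeg98} A. Zeghib, \textit{The identity component of the isometry group of a compact Lorentz manifold}, Duke Math. J. \textbf{92} (1998).

\end{thebibliography}

\end{document}
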